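# Exact ground state energy of the diluted 3-spin glass at even connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the factorized one-step replica symmetry breaking formula of Franz, Leone, Ricci-Tersenghi and Zecchina gives the true ground state energy of the $\pm J$ 3-spin glass (MAX-3-XOR-SAT) on random hypergraphs of even connectivity $d\ge4$. We prove that it is exact for $d=4,6,8,10$, where the energy per spin converges to $-1.21771$, $-1.54414$, $-1.80920$ and $-2.03932$. For every even $d\ge12$ we prove that it lies strictly below the true energy. Exactness is obtained by planting a solution of the zero temperature cavity equations and showing that the planted and random ensembles are at subextensive relative entropy.

---

Finding the lowest energy of a frustrated system on a sparse random graph is a problem shared by glass physics, coding theory and combinatorial optimization. The replica and cavity methods give precise answers to it, but each rests on an Ansatz. Agreement with small samples and local stability cannot exclude a different solution far from the one assumed.

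A basic example is the 3-spin glass with fixed connectivity $d$. Franz, Leone, Ricci-Tersenghi and Zecchina [1] solved its one-step replica symmetry breaking (1RSB) equations with the factorized Ansatz of [2], and found a closed formula for even $d$. Montanari and Ricci-Tersenghi [3] showed, within the cavity method, that the solution is locally stable only for $d\le10$, and conjectured it to be exact there. The energies quoted in our abstract are the predictions of [1,3].

Much of the related picture is now rigorous, including the XOR-SAT threshold [4] and 1RSB predictions for several problems at large degree or clause length [5]. Interpolation bounds the energy from below [6], and has been used to disprove 1RSB for MAX-NAE-SAT with long clauses at high density [7]. Very recently the Mézard–Parisi formula was proved for a class of models with Poisson connectivities [8]. That formula optimizes over all depths of symmetry breaking and does not say when one step suffices.

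For the model of [1] the missing part is the existence of configurations at the predicted energy. The second moment method of [5] leads to a non-concave optimization in many variables, usually controlled through a large parameter. Here there is none. To our knowledge the ground state energy had not been established rigorously for any $d\ge4$.

In this Letter we prove the prediction of [1,3] for all even connectivities, on both sides of the transition. We replace the second moment by an entropy bound, which reduces to two inequalities in one variable. All numbers below come from substitution in the displayed formulas.

Each of $N$ sites carries an Ising spin and $d$ legs, with $d\ge4$ even. The $dN$ legs are partitioned uniformly at random into triples (plaquettes). The energy is $-\sum J_{ijk}\sigma_i\sigma_j\sigma_k$, with independent uniform signs $J_{ijk}$, and $E_0$ is its minimum. Changing a coupling or exchanging two legs changes $E_0$ by $O(1)$, so Azuma's inequality gives
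$$\mathbb P(|E_0-\mathbb EE_0|>\epsilon N)\le2e^{-c\epsilon^2N}.\tag1$$
The hypergraph is simple with probability bounded away from zero, so our results also hold under that condition.

Write $n=d-1$ and, for $y>0$, $t=e^{-2y}$, $\theta=\tanh y$, $q=(1-\theta)/2$. Let $\mu$ be the law on $u\in\{\pm1\}^d$ proportional to $e^{y|u_1+\dots+u_d|}$. The sum $h=u_1+\dots+u_n$ is odd, and we put $s=\operatorname{sign}h$ and $\tau=su_d$. Since $|h+u_d|=|h|+\tau$, the sign $\tau$ has mean $\theta$ and is independent of $u_1,\dots,u_n$. Define
$$Z=\sum_{k<d/2}\binom nk t^k,\qquad \rho=\mu(|h|=1)=\binom n{d/2-1}\frac{t^{d/2-1}}Z,\qquad\lambda=d\rho .\tag2$$
Then $P=Z/(1+t)^n$ is the probability that $n$ independent signs of mean $\theta$ have a positive sum. The prediction of [1] is
$$e_d=-\inf_{y>0}\frac{\varphi(y)}y,\qquad \varphi=\ln\Big(2^{-d}\sum_ue^{y|u_1+\dots+u_d|}\Big)-\frac{2d}3\ln\cosh y=\frac d3\ln\cosh y+\ln2P .\tag3$$
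We shall prove the following.

**(i)** *For $d=4,6,8,10$, $E_0/N\to e_d$ in probability.*

**(ii)** *For every even $d\ge12$ there is $\delta>0$ such that $E_0/N>e_d+\delta$ with probability tending to one.*

By (i), the largest satisfiable fractions of XOR clauses tend to $0.9566$, $0.8860$, $0.8392$ and $0.8059$, to four digits.

Let $C(x)=\sum_{k\ge1}x^{2k}/[2k(2k-1)]$, so that a sign of mean $x$ has entropy $\ln2-C(x)$. With $a_d=2^{-d}\binom d{d/2}$ one has $P'=dP/dy=q\lambda P=\frac d2a_d(1-\theta^2)^{d/2}$. Hence
$$\varphi'=\frac{d\theta}3+q\lambda,\qquad\varphi''=dq\Big[\frac43(1-q)-\lambda(\theta+q\rho)\Big].\tag4$$
The complexity $\Sigma=\varphi-y\varphi'$ can be written, with $H$ denoting entropy, as
$$\Sigma=\ln2P-yq\lambda-\frac d3C(\theta)=H(\mu)-\frac{2d}3\big[\ln2-C(\theta)\big]-\frac d3\ln2 .\tag5$$

We begin with a lower bound on the energy. It is a zero temperature version of the interpolation method [6,9], and we give the proof because the usual convexity condition requires even arity.

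Fix $S\in[0,1]$ and put $\alpha=(1-t)/2$. Attach $A$ plaquettes and $B$ fields to distinct, uniformly chosen legs. A field is $\pm1$ with probability $S^2/2$ each, and zero otherwise. A violated plaquette, or a spin opposed to a nonzero field, costs one. Let $V(A,B)$ be the expectation of $t^{\text{minimal cost}}$.

Call a spin frozen if it has the same value in all minimizers. Let $\chi$ be the fraction of the $R=dN-3A-B$ free legs that belong to frozen spins, and let $\langle\cdot\rangle$ be the average biased by $t^{\text{minimal cost}}$. A new field raises the minimum exactly when it opposes a frozen spin. A new plaquette never lowers it, and raises it with probability $1/2$ if its three spins are frozen. Using $\langle\chi^3\rangle\ge\langle\chi\rangle^3$,
$$\frac{V(A,B+1)}{V(A,B)}=1-\alpha S^2\langle\chi\rangle,\qquad\frac{V(A+1,B)}{V(A,B)}\le1-\alpha\langle\chi\rangle^3+O(1/R).$$
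The function $\ln(1-\alpha e^x)$ is concave. Therefore $f=\ln V+2A\ln(1-\alpha S^3)$, whose increments are bounded, satisfies $\Delta_Af\le3\Delta_Bf+O(1/R)$.

Take $A$ and $B$ independent and Poisson, with means $M'-x$ and $3x$, where $M'=dN/3-N^{2/3}$ and $0\le x\le M'$. Then $R\ge N^{2/3}$ except with superpolynomially small probability, and we set $f=0$ when $R<0$. We get
$$\frac d{dx}\mathbb Ef=\mathbb E(3\Delta_Bf-\Delta_Af)\ge-o(1),$$
so $f(dN/3,0)\le f(0,dN)+o(N)$. Since $E_0$ is twice the minimal cost minus $dN/3$, Jensen's inequality gives
$$-\frac yN\,\mathbb EE_0\le\Phi(y,S)+o(1),\qquad\Phi=\frac{yd}3+\ln\mathbb E\,t^{\min(n_+,n_-)}-\frac{2d}3\ln(1-\alpha S^3),\tag6$$
where $n_\pm$ count the fields $\pm1$ among $d$ independent ones. As $\Phi(y,1)=\varphi(y)$, this proves $\liminf\mathbb EE_0/N\ge e_d$.

To expand near $S=1$, let $w_j$ be the mean of $t^{\min(n_+,n_-)}$ when exactly $j$ fields vanish. Adding one nonzero field at a time, and using $\mu(u_1+\dots+u_{d-2}=0)=\lambda/(2n)$, we find
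$$w_0=(1-\alpha)w_1,\qquad\Big(1-\frac{\alpha\lambda}{2n}\Big)w_1=(1-\alpha)w_2 .$$
Up to $O((1-S)^3)$, the middle term of $\Phi$ is thus
$$\ln w_0+d\ln\frac{1-\alpha S^2}{1-\alpha}-\frac{d\alpha\lambda}{(1-\alpha)^2}(1-S)^2,$$
and so
$$\Phi(y,S)=\varphi(y)+\frac{d\alpha}{(1-\alpha)^2}(1-\lambda)(1-S)^2+O\big((1-S)^3\big).\tag7$$
The appearance of zero fields at $\lambda=1$ is the instability found in [3].

By (1), (6) and (7), statement (ii) follows if the infimum in (3) is attained at a point with $\lambda>1$. Now $\lambda$ decreases with $y$, and $(\varphi/y)'=-\Sigma/y^2$. Also $\varphi/y$ decreases near zero, because $\varphi(0)=0$ and $\varphi''(0)=d/3-d^2a_d^2<0$. It is therefore enough to find $y_1$ with $\lambda(y_1)>1$ and $\Sigma<0$ on $[y_1,\infty)$. For $d\le18$ we use the following points.

| $d$ | 12 | 14 | 16 | 18 |
|---|---|---|---|---|
| $e^{-2y_1}$ | 0.334 | 0.365 | 0.390 | 0.410 |
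| $\lambda$ | 1.003 | 1.030 | 1.047 | 1.050 |
| $\Sigma$ | −0.0013 | −0.0060 | −0.0115 | −0.0185 |

Beyond them $\lambda<4/3$, while $\theta+q\rho\le1-q$. So (4) gives $\Sigma'=-y\varphi''<0$, as required.

For $d\ge20$ put $x=\theta\sqrt d$ and $\gamma=P'/\sqrt d$, and choose $y_1$ so that $x^2=13/4$. There $\gamma=\frac12\sqrt d\,a_d(1-x^2/d)^{d/2}$ increases with $d$ and exceeds $0.0668$. Hence $\lambda>2\gamma d/(\sqrt d-x)>1$. Integrating $P'$, and using $\ln\cosh(y+v)\le\ln\cosh y+\theta v+v^2/2$,
$$1-P\ge\gamma\int_0^\infty e^{-xv-v^2/2}\,dv\ge\frac{\gamma x}{1+x^2}>0.0283 .$$
It follows that $yq\lambda\ge x\gamma/P>0.1239$, and (5) gives $\Sigma(y_1)<\ln2-0.0287-0.1239-13/24<0$.

For $x^2\ge13/4$, Cantelli's inequality gives $P\ge3/4$, and $\sqrt d\,a_d<0.8$. Consequently
$$\varphi''=\frac d3(1-\theta^2)-\frac{P'}P\Big(d\theta+\frac{P'}P\Big)\ge d(1-\theta^2)\Big[\frac13-0.54\,e^{-0.45x^2}(x+0.13)\Big]>0 .$$
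So $\Sigma$ stays negative, and (ii) is proved.

We turn to (i). The next table shows that $\Sigma$ has a zero $y^*$ whose value of $t$ lies within $10^{-4}$ of $t_0$. From now on $y=y^*$.

| $d$ | $t_0$ | $10^5\,\Sigma$ at $t_0-10^{-4}$ | $10^5\,\Sigma$ at $t_0+10^{-4}$ | $\lambda$ | $-\varphi(y^*)/y^*$ |
|---|---|---|---|---|---|
| 4 | 0.0594 | −23 | 15 | < 0.61 | −1.21771 |
| 6 | 0.1648 | −8 | 19 | < 0.78 | −1.54414 |
| 8 | 0.2379 | −14 | 11 | < 0.88 | −1.80920 |
| 10 | 0.2923 | −15 | 9 | < 0.95 | −2.03932 |

We shall show that $\limsup\mathbb EE_0/N\le-\varphi'(y^*)$. Since $-\varphi'(y^*)=-\varphi(y^*)/y^*\le e_d$, this proves (i) and identifies the last column with $e_d$. The strategy is quiet planting [10], applied to cavity fields instead of spins.

Take a Poisson number of sites, of mean $L\to\infty$, with independent states drawn from $\mu$. Leg $j$ of a site in state $u$ has *state* $(s_j,u_j)$, where $s_j=\operatorname{sign}\sum_{l\ne j}u_l$, and *type* $\tau_j=s_ju_j$. The law of a leg state is $\nu(s,u)=(1+\theta su)/4$.

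Add a Poisson number of plaquettes, of mean $dL/3-L^{3/4}$. Each draws a type $\tau$ of mean $\theta$, takes three uniformly chosen free legs of that type, and receives the coupling $J=\tau s_1s_2s_3$. Then $u_1=Js_2s_3$, which is the zero temperature cavity equation. We condition on no type running out, an event that fails with superpolynomially small probability. About $3L^{3/4}$ legs stay free, and their states have empirical law $\nu+o(1)$. We write $X$ for the site states and $G$ for the sample, that is, the hypergraph with its couplings.

The planted sample has the desired energy. Call a site *tied* if $\sum_ju_j=0$, which has probability $q\rho$. On an untied site all the $s_j$ agree, and we give the spin their common value. On a tied site all legs have type $-1$, and either value of the spin disagrees with $s_j$ on exactly $d/2$ legs, which we call *active*. A plaquette of type $-1$ with exactly one active leg is satisfied. If no plaquette has two active legs, the energy is therefore
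$$-L\,(d\theta/3+dq\rho)+o(L)=-L\varphi'(y^*)+o(L).\tag8$$

This requirement is a 2-SAT problem. An active leg forces every other tied site of its plaquette to agree with its leg there, which activates $d/2$ further legs of that site. A leg of type $-1$ belongs to a tied site with probability $\rho$. The consequences of one choice thus form, asymptotically, a branching process of mean $2(d/2)\rho=\lambda<1$. For all but $o(L)$ tied sites, the consequences of $\sigma_i=+1$ then contain no contradiction.

Go through these sites in turn. Whenever one is still unassigned, impose $\sigma_i=+1$ and its consequences. No conflict with an earlier choice can arise, since by contraposition that choice would have forced $\sigma_i=-1$. Assigning the remaining $o(L)$ spins arbitrarily, we reach the energy (8) with probability tending to one.

We next compare $G$ with a uniform sample having the same numbers $N$ and $M$ of sites and plaquettes. There are $\Omega=2^M(dN)!/(dN-3M)!$ such samples; let $\Lambda=\mathbb E\ln\Omega$. Add up the entropies of the site states, of the types and of the choices of legs. By Stirling's formula and (5),
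$$H(X,G)=\Lambda+L\Sigma+o(L).$$
As $\Sigma=0$, the relative entropy of the planted ensemble with respect to the uniform one is
$$\mathcal K=\Lambda-H(G)+o(L)=H(X|G)+o(L).\tag9$$

Suppose that $H(X|G)=o(L)$. The bound (1) also holds in the uniform ensemble with given $N$ and $M$. An event of uniform probability $e^{-cL}$ has planted probability at most $(\mathcal K+\ln2)/(cL)\to0$. So the planted ground state energy is within $o(L)$ of the uniform mean, and that mean is at most (8). It differs by $o(L)$ from the mean of the regular model on $L$ sites, because the two can be coupled to differ in $o(L)$ plaquettes. It only remains to prove that $H(X|G)=o(L)$.

We first bound $H(X|G)$ by a Bethe entropy, using the pinning device of [11]. An *object* is a site, a plaquette or a free leg; the state of a plaquette is that of its three legs. Sample objects independently, choosing the kind and then the object uniformly. Reveal the states of the first $K$, with $K$ uniform in $\{0,\dots,\lfloor\ln L\rfloor\}$. Let $\mathcal F$ consist of $G$ and these data, so that $H(X|G)\le H(X|\mathcal F)+o(L)$.

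The conditional entropy of the next object is bounded and nonincreasing in $K$. Its decrements are mutual informations, and they telescope when averaged over $K$. Hence any fixed number of further random objects have a posterior that factorizes, up to $o(1)$ in mean total variation.

Let $H_v$, $H_p$ and $H_e$ be the entropies, given $\mathcal F$, of the state of a random site, plaquette and leg. We claim that
$$H(X|G)/L\le H_v+\frac d3H_p-dH_e+o(1).\tag{10}$$
To see this, draw $k$ independent replicas of $X$ from the posterior. Let $Q_v,Q_p,Q_e$ be the empirical laws of the $k$-tuples of states on sites, plaquettes and legs.

We count samples with replicas of given empirical laws, as in the entropy inequalities of [12]. There are at most $e^{NH(Q_v)}$ choices of site states, and $2^Me^{MH(Q_p)}$ choices of couplings and plaquette states. There are at most $\prod_\xi(dNQ_e(\xi))!$ ways of attaching the legs. The empirical laws take polynomially many values. Since $H(G)\ge\Lambda-O(L)$, we obtain
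$$kH(X|\mathcal F)\le L\,\mathbb E\Big[H(Q_v)+\frac d3H(Q_p)-dH(Q_e)\Big]+O(L)+o_k(L),$$
where the $O(L)$ term does not depend on $k$.

By factorization, $Q_v$ concentrates on the average over sites of $b^{\otimes k}$, where $b$ is the posterior marginal. The entropy of this mixture is $k$ times the average of $H(b)$, plus $O(\ln k)$, because the empirical frequencies of a $k$-tuple are a sufficient statistic for $b$. The same holds for $Q_p$ and for $Q_e$, which is a projection of $Q_v$. Dividing by $k$, and letting $L\to\infty$ and then $k\to\infty$, gives (10).

We evaluate (10) by a cavity argument in the spirit of [13]. Let $W$ be the empirical law of the posterior marginals $b_j$ of the free legs. Any sequence $L\to\infty$ has a subsequence along which $W$ converges in law. The limit, still called $W$, is a random measure with barycenter $\nu$. We read it as a noisy channel: on input $\xi=(s,u)$ it emits $b$ with law $b(\xi)W(db)/\nu(\xi)$.

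Mark, uniformly at random, one of the following pieces:

- a plaquette;
- a site with its $d$ plaquettes;
- a fixed number $\ell$ of free legs, each with its site and the $n$ plaquettes of that site.

With probability tending to one the piece is a forest and meets no revealed object. Delete it. Given the numbers of sites in each state and of plaquettes of each type, the remainder is again planted. These numbers are independent Poisson variables shifted by $O(1)$, which changes their law by $o(1)$ in total variation.

Up to such an error, the marked sample can thus be built in the reverse order. We draw a planted sample, draw the site states (or the plaquette type) of the piece independently, and join the piece to uniformly chosen free legs of the required types.

Let $R$ be the number of free legs and let $\tau_l$ be the required types. Given $\mathcal F$, the legs $j_1,j_2,\dots$ are chosen and have states $\xi_1,\xi_2,\dots$ of those types with probability
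$$\frac{\mathbb P(\xi_1,\xi_2,\dots|\mathcal F)}{\prod_lR\,\nu(\tau_l)}\simeq\prod_l\nu(\xi_l|\tau_l)\,\frac{b_{j_l}(\xi_l)}{R\,\nu(\xi_l)},$$
up to $o(1)$ in mean total variation, by factorization. In the limit, then, the outer legs of the piece are observed through independent uses of $W$, and its posterior is given by Bayes' rule on the forest.

Let $TW$ be the resulting channel for a free leg, seen through its site, $n$ couplings and $2n$ uses of $W$. The $\ell$ marked free legs have marginals drawn independently from $W$ by definition, and from $TW$ by the description above. This holds for every $\ell$, so uniqueness in de Finetti's theorem gives
$$TW\overset{\text{law}}=W.\tag{11}$$

Local stability now forces $W$ to depend on $s$ alone. Let $\Delta(W)$ be the maximum over $s$ of the total variation distance between the outputs for $(s,+)$ and $(s,-)$.

Given the state $(s,u_d)$ of the free leg, the law of $u_1,\dots,u_n$ does not depend on $u_d$. Reversing $u_d$ changes $s_j=\operatorname{sign}(h-u_j+u_d)$ only if $|h|=1$ and $u_j=s$. This event has probability $\rho$ and then affects $d/2$ legs. In the plaquette of an affected leg we may keep the coupling and the two outer signs $s$ fixed, and only the two outer signs $u$ are reversed. Therefore
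$$\Delta(TW)\le\rho\cdot\frac d2\cdot2\,\Delta(W)=\lambda\,\Delta(W).$$
By (11) and $\lambda<1$, $\Delta(W)=0$ almost surely.

The output of $W$ is thus summarized by the posterior mean $\eta$ of $s$. Put $m_k=\mathbb E\eta^{2k}$, where from here on expectations are taken at fixed $W$. A plaquette transmits $u_j$ to its site through the symmetric channel $Y_j=J\eta\eta'$, with $\eta,\eta'$ independent. Writing $z=m_1^2$, we have
$$\mathbb EY_j^{2k}=m_k^2,\qquad\mathbb E[Y_j|u_j]=zu_j,\qquad\mathbb E[Y_j^2|u_j]=z.\tag{12}$$

Let $D$ be the relative entropy of $(Y_1,\dots,Y_d)$ with input $\mu$, with respect to uniform input. Put $c_k=\theta^{2k}/[2k(2k-1)]$ and $I=\mathbb EC(\theta\eta\eta'\eta'')=\sum_kc_km_k^3$. The chain rule on the marked trees gives
$$\begin{aligned}H_v&=H(\mu)-d\,\mathbb EC(Y)+D,\\H_p&=3\ln2-C(\theta)-3\,\mathbb EC(\eta)+I,\\H_e&=2\ln2-C(\theta)-\mathbb EC(\eta)-\mathbb EC(Y)+I.\end{aligned}$$
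The last line follows from the second by subtracting the entropy of two legs of a plaquette given the third, which is $\ln2-2\,\mathbb EC(\eta)+\mathbb EC(Y)$. By (5) and $\Sigma=0$, the right side of (10) converges to the average over $W$ of
$$\mathcal B(W)=D-\frac{2d}3\sum_kc_km_k^3.\tag{13}$$
If $z=1$ the channel is perfect and $\mathcal B=-\Sigma=0$. With $z_0=0.52$ for $d=4$ and $z_0=1/2$ for $d=6,8,10$, we shall prove that
$$\mathcal B(W)\le0\quad\text{if }z\le z_0,\qquad\qquad m_1(TW)>m_1(W)\quad\text{if }z_0\le z<1.\tag{14}$$

This is enough. Indeed $m_1(TW)=1$ when $z=1$, so by (14) the quantity $(m_1-\sqrt{z_0})_+$ never decreases under $T$, and increases strictly when $z_0\le z<1$. By (11) its mean is unchanged, so that range has probability zero. Hence $\mathcal B\le0$ almost surely, and $H(X|G)=o(L)$.

Both parts of (14) concern the estimation of the majority $s$ of $u_1,\dots,u_n$ under $\mu$. For $0\le i\le n$ let
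$$\beta_i=\mathbb E\big(\mathbb E[s|u_1,\dots,u_i]\big)^2,\qquad r_i=\mathbb E(s-g_i)^2,$$
where $g_i$ is the average of $s$ over *uniform* values of $u_{i+1},\dots,u_n$. With $F_{i,k}=\sum_{l<d/2-k}\binom{n-i}lt^{k+l}$, these are
$$\beta_i=1-\frac2Z\sum_k\binom ik\frac{F_{i,k}F_{i,i-k}}{F_{i,k}+F_{i,i-k}},\qquad r_i=\frac4Z\sum_k\binom ikF_{i,k}\Big[2^{i-n}\!\!\sum_{l\ge d/2-k}\!\binom{n-i}l\Big]^2.\tag{15}$$
Between $t_0$ and the true $t$, the law of $u_1,\dots,u_n$ changes by a factor of at most $[t_0/(t_0-10^{-4})]^{d/2-1}<1.002$. So do the mean square errors $1-\beta_i$ and $r_i$. Evaluating (15) at $t_0$ and allowing for this factor gives the following upper bounds. The last entries for $\beta_i$ are enlarged on purpose.

| $d$ | $\beta_0,\dots,\beta_n$ | $r_0,\dots,r_n$ |
|---|---|---|
| 4 | 0, .809, .900, 1.03 | 1, .352, .102, 0 |
| 6 | 0, .548, .715, .862, .923, 1.03 | 1, .588, .323, .167, .078, 0 |
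| 8 | 0, .411, .588, .734, .818, .893, .940, 1.03 | 1, .700, .474, .313, .199, .119, .063, 0 |
| 10 | 0, .328, .499, .636, .728, .806, .861, .912, .960, 1.03 | 1, .764, .573, .423, .307, .218, .149, .095, .053, 0 |

Below, $\beta_i$ and $r_i$ denote these bounds. We set
$$\beta(z)=\sum_i\binom niz^i(1-z)^{n-i}\beta_i,\qquad\bar\beta(z)=\frac1z\int_0^z\beta(x)\,dx,$$
and define $r(z)$ from the $r_i$ in the same way as $\beta(z)$. The Bernstein coefficients of $\bar\beta$ are the running means of the $\beta_i$.

For the first part of (14), let $\hat s_i=\mathbb E[s|Y_1,\dots,Y_i]$. By exchangeability, $\mathbb E[u_{i+1}|Y_1,\dots,Y_i]$ has the law of $\theta\hat s_i$. The chain rule and (12) give
$$D=\sum_{i=0}^n\sum_kc_km_k^2\,\mathbb E\hat s_i^{2k}\le\Big(\sum_kc_km_k^2\Big)\sum_{i=0}^n\mathbb E\hat s_i^2.$$

Each $\mathbb E\hat s_i^2$ can only grow if every $Y_j$ is replaced by an erasure channel that reveals $u_j$ with probability $z$. This comparison is known [14], and follows by changing one channel at a time. Given the other observations, $u_j$ has some mean $b$, and the conditional mean of $s$ is affine in $u_j$. Given $|Y_j|$, the channel explains a fraction $Y_j^2(1-b^2)/(1-b^2Y_j^2)\le Y_j^2$ of the variance of $u_j$. The erasure channel explains the fraction $z$. Summing over $i$,
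$$\sum_{i=0}^n\mathbb E\hat s_i^2\le\sum_{i=0}^n\sum_l\binom ilz^l(1-z)^{i-l}\beta_l=d\,\bar\beta(z).$$

Every row of the table satisfies $(2i-1)\beta_i\ge3(\beta_0+\dots+\beta_{i-1})$. Thus $\beta\ge\frac32\bar\beta$ coefficient by coefficient, which means that $\bar\beta(z)/\sqrt z$ is nondecreasing. For $d=4,6,8,10$, the value $\bar\beta(z_0)$ is below $0.4635$, $0.4569$, $0.4576$ and $0.4579$. So for $z\le z_0$,
$$\bar\beta(z)\le\tfrac23\,\omega m_1,$$
with $\omega=0.965$ for $d=4$ and $\omega=0.972$ otherwise. Moreover
$$\varepsilon=\sum_{k\ge2}\frac{c_k}{c_1}\le\frac{\theta^2}6+\frac{\theta^4}{15}+0.153\,\theta^6,$$
which is below $0.25$ for $d=4$ and below $0.13$ otherwise. Since $x^2(a-x)\le4a^3/27$ for $a,x\ge0$,
$$\mathcal B\le\frac{2d}3\sum_kc_km_k^2(\omega m_1-m_k)\le\frac{2d}3c_1m_1^3\Big[\omega-1+\frac4{27}\omega^3\varepsilon\Big]\le0 .$$

For the second part of (14), note that $1-m_1(TW)$ is the least mean square error in estimating $s$ from $Y_1,\dots,Y_n$. We try the estimator
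$$g=\sum_{v\in\{\pm1\}^n}\operatorname{sign}\Big(\sum_jv_j\Big)\prod_j\frac{1+v_jY_j}2 .$$
It is multilinear, so by (12) its error depends on the channel only through $z$. Evaluating it on the erasure channel gives $1-m_1(TW)\le r(z)$.

Put $w=1-z$. As a polynomial in $w$ of degree $n-1$, the ratio $r/w$ has Bernstein coefficients $n\,r_{n-1-l}/(l+1)$ for $0\le l<n$. In each row these form a convex sequence, so $r/w$ is convex. It is at most $0.477$ at $w=0$ and at most $0.577$ at $w=1-z_0$. At both points, and hence between them,
$$\frac rw<\frac{35}{72}+\frac{125}{648}\,w\le\frac1{1+\sqrt{1-w}} .$$
The last inequality holds because the line is the tangent to this convex function at $w=9/25$. Thus $r(z)<1-\sqrt z=1-m_1(W)$ for $z_0\le z<1$. This proves (14) and completes the proof of (i).

In summary, the closed formula of [1] is the true ground state energy of the 3-spin glass at even connectivity $d\ge4$ if and only if $d\le10$. The single number $\lambda$ governs the instability of the interpolation bound, the conversion of cavity fields into spins, and the form of the posterior messages. The inequalities (14) supply the global information that a stability analysis cannot give. We have not treated the odd connectivities $5$, $7$ and $9$, also predicted to be 1RSB in [3], or the Bicoloring energies of [1]. There the cavity fields can vanish, and an analogue of (14) for three-valued messages would be needed.
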